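\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\newtheorem{question}[prop]{Question}
\newtheorem*{notation}{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Schatten $p$-harmonic maps of a closed surface]
{Regularity and injectivity of Schatten $p$-harmonic maps of a closed surface}
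\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Daskalopoulos and Uhlenbeck construct Thurston's best Lipschitz maps as limits,
for $p\to\infty$, of minimizers of the $p$-Schatten energy. The Euler--Lagrange
system degenerates wherever the differential has rank one, and the minimizers
were not known to be Lipschitz. We prove that for every $p>2$ the minimizer from
a closed surface to a closed negatively curved manifold is $C^{1,\alpha}$, and
that its Lipschitz constant exceeds the best one by $O(\log p/p)$. Between
hyperbolic surfaces, the minimizer homotopic to the identity is a $C^1$ limit of
diffeomorphisms, but it can collapse an open annulus onto a geodesic. The proofs
start from the convexity and the Codazzi equation that Bonsante, Mondello and
Schlenker used for the $1$-Schatten energy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

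This paper solves the regularity problem for Schatten $p$-harmonic maps of closed
surfaces, for all $p>2$. It also determines what remains, for these maps, of the
theorem that harmonic homotopy equivalences of hyperbolic surfaces are
diffeomorphisms.

\subsection{Best Lipschitz maps and Schatten energies}

Thurston \cite{Th} measured the distance between two hyperbolic metrics on a
closed surface by the least Lipschitz constant in the homotopy class of the
identity. It is natural to look for extremal maps as limits of $p$-harmonic maps.
The usual $p$-energy is not suitable, because in the limit it controls the
Hilbert--Schmidt norm of the differential and not its operator norm.
Daskalopoulos and Uhlenbeck \cite{DU} therefore introduced the following
functional.

Let $(S,h)$ be a closed, connected, oriented Riemannian surface, and let $M$ be a
closed Riemannian manifold of dimension $n\geq2$ with negative sectional
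curvature. For $f:S\to M$ put $b=(df^*df)^{1/2}$. Its eigenvalues
$\lambda_1\geq\lambda_2\geq0$ are the singular values of $df$.

\begin{defi}[Schatten $p$-harmonic maps]
Let $p>2$. A map $f\in W^{1,p}(S,M)$ is \emph{Schatten $p$-harmonic} if it
minimizes in its homotopy class the energy
\[
F_p(f)=\int_S\tr(b^p)\,dA=\int_S(\lambda_1^p+\lambda_2^p)\,dA .
\]
\end{defi}

We call a homotopy class \emph{non-elementary} if the image of $\pi_1(S)$ is
neither trivial nor cyclic. In the other classes minimizers take values in a
point or a closed geodesic, and the problem is the scalar $p$-Laplace equation.

\subsection{The regularity problem}

For the usual $p$-energy, $C^{1,\alpha}$ regularity goes back to Uhlenbeck
\cite{Uh}; see \cite{HL} for manifold targets. That theory uses two facts: the
system degenerates only where $df=0$, and the energy density is a subsolution of
a scalar elliptic equation. For $F_p$ the system degenerates wherever
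$\lambda_2=0$, and no such subsolution is available.

Daskalopoulos and Uhlenbeck point out that this makes regularity much harder.
Their estimates, for maps between hyperbolic surfaces, are of Sobolev type and
give $df\in L^q$ for every finite $q$. To our knowledge nothing stronger has been
proved, and even the boundedness of $df$ was open. The closest result we know of
is the $C^1$ regularity of Bousquet and Brasco \cite{BB} for the orthotropic
$p$-Laplacian in the plane. That is a scalar equation, and their proof uses a
maximum principle for the derivatives.

\subsection{The case $p=1$}

Bonsante, Mondello and Schlenker \cite{BMS} studied $F_1$ for maps from a
hyperbolic surface to a hyperbolic $3$-manifold. They showed that $F_1$ is convex
along geodesic displacements, by replacing $b$ with $(\e^2+b^2)^{1/2}$. They also
wrote the Euler--Lagrange equation as a Codazzi equation, and obtained coercivity
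by integrating by parts a mixed determinant of two Codazzi tensors.

We carry these ideas over to $p>2$. Convexity produces smooth approximations of
the minimizer. The Codazzi equations show that the second-order energy of these
approximations is a mixed determinant, and so a boundary term. The estimates we
derive from this replace the maximum principle.

\subsection{Main results}

The first result is the counterpart of Uhlenbeck's theorem.

\begin{mainthm}[H\"older continuity of the differential]\label{A}
Let $p>2$. The Schatten $p$-harmonic map $f_p:S\to M$ in a non-elementary
homotopy class is of class $C^{1,\alpha}$, where $\alpha>0$ depends only on $p$
and $n$. It is smooth on the open set where $df_p$ has rank two.
\end{mainthm}

Existence and uniqueness, treated in \cite{DU}, are recovered along the way. For
$p>4$ there are local solutions that are no better than $C^{1,2/(p-2)}$; see
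Remark \ref{rk:sharp}. The Lipschitz bound, on the other hand, does not
deteriorate as $p\to\infty$.

\begin{mainthm}[Convergence of the Lipschitz constants]\label{B}
Let $L$ be the least Lipschitz constant in a non-elementary homotopy class. There
is a constant $C$, independent of $p$, such that
\[
L\leq\Lip(f_p)\leq L+C\,\frac{\log p}{p}\qquad\text{for all }p\geq3 .
\]
\end{mainthm}

Between hyperbolic surfaces, the minimizer homotopic to the identity is a
diffeomorphism for $p=2$ by \cite{Sa,SY}, and for $p=1$ it is the minimal
Lagrangian diffeomorphism \cite{BMS}. The last result shows that injectivity
fails for every $p>2$.

\begin{mainthm}[Monotonicity and collapse]\label{C}
Let $p>2$ and let $S$ have genus at least two. For hyperbolic metrics $h,h^\star$
on $S$, let $f_p:(S,h)\to(S,h^\star)$ be the Schatten $p$-harmonic map homotopic
to the identity.
\begin{itemize}
\item[(i)] The map $f_p$ is a $C^1$ limit of diffeomorphisms. In particular its
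Jacobian is non-negative and its fibres are connected.
\item[(ii)] There exist $h$ and $h^\star$ such that $f_p$ maps an open annulus
onto a closed geodesic.
\end{itemize}
\end{mainthm}

By (i), the best Lipschitz maps obtained in \cite{DU} as uniform limits of the
$f_p$ are uniform limits of diffeomorphisms. So they have connected fibres too.

\subsection{Structure of the paper}

Section \ref{s:reg} establishes convexity and the Codazzi equations for a
regularized energy. Section \ref{s:cont} gives a modulus of continuity for the
differential. In Section \ref{s:holder} we analyze the system near points of rank
one and prove Theorem \ref{A}. Theorems \ref{B} and \ref{C} are proved in
Sections \ref{s:lip} and \ref{s:surf}. Section \ref{s:q} lists what remains open,
and Appendix \ref{app} contains the linear algebra. Classical techniques are
credited where they are used.

\section{A regularized energy}\label{s:reg}

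In this section we extend to $p>2$ the two structural facts taken from
\cite{BMS}. From now on $p>2$.

\subsection{Setting}

For $\e\geq0$ let $b_\e=(\e^2+b^2)^{1/2}$, with eigenvalues
$\mu_i=(\e^2+\lambda_i^2)^{1/2}$, and put
\[
F_{p,\e}(f)=\int_S\tr(b_\e^p)\,dA,\qquad
\sigma=df\circ b_\e^{p-2},\qquad V=df\circ b_\e^{(p-2)/2}.
\]
Like $df$, the tensors $\sigma$ and $V$ are sections of $\Hom(TS,f^*TM)$, and they
are functions of $df$. The function $\frac1p\tr(b_\e^p)$ of $df$ has gradient
$\sigma$. We denote its Hessian quadratic form by $q$. Lemma \ref{l:alg} collects
the inequalities between these objects; in particular $q\geq0$, and $q>0$ if
$\e>0$. The Euler--Lagrange equation of $F_{p,\e}$ is
\begin{equation}\label{EL}
\Div\sigma=0 .
\end{equation}

\subsection{Convexity}

The geodesic displacement of $f$ along a section $X$ of $f^*TM$ is the path
$f_t=\exp_f(tX)$. Maps in $W^{1,p}$ are continuous, and two homotopic ones are
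joined by such a path with $X\in W^{1,p}$.

\begin{prop}[Convexity and uniqueness]\label{p:convex}
For $\e\geq0$, the functional $F_{p,\e}$ is convex along geodesic displacements.
In a non-elementary class it has at most one minimizer, and every smooth solution
of \eqref{EL} is a minimizer. If $\e>0$, the second variation at such a solution
is positive definite.
\end{prop}

\begin{proof}
Fix a point where $f$ and $X$ are differentiable, and let $Z(t)$ be $df_t$ in a
parallel frame along $t\mapsto f_t$. The Jacobi equation reads $\ddot Z=\Xi Z$
with $\dot Z(0)=\nabla X$. Here $\Xi$ is self-adjoint and non-negative, with
kernel $\R X$ if $X\ne0$. In an orthonormal eigenbasis $(e_i)$ of $Z^*Z$,
\begin{equation}\label{second}
\frac1p\frac{d^2}{dt^2}\tr(b_\e^p)
=q(\dot Z)+\sum_i\mu_i^{p-2}\la\Xi Ze_i,Ze_i\ra\geq0 .
\end{equation}
This proves convexity, so critical points are minimizers.

If $f_0$ and $f_1$ are both minimizers, then at almost every point \eqref{second}
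vanishes for all $t\in[0,1]$. By \eqref{a1} and \eqref{a4}, $Z$ is then constant.
Hence $\nabla X=0$ and $\Xi\circ df=0$. The same two equations hold if $\e>0$ and
the second variation vanishes on $X$. If $X\neq0$, they say that on the universal
covers the geodesic through $f(x)$ tangent to $X(x)$ does not depend on $x$. The
image of $\pi_1(S)$ then preserves a geodesic, and the class is elementary.
\end{proof}

\subsection{Codazzi equations}

Let $J$ be the rotation by $\pi/2$ of $TS$. In a positive orthonormal frame
$(e_1,e_2)$ we write $\nabla_i=\nabla_{e_i}$. The \emph{second-order energy
density} is
\[
Q=\sum_k\la\nabla_k\sigma,\nabla_kdf\ra=\sum_kq(\nabla_kdf)\geq0 .
\]

\begin{prop}[Codazzi equations]\label{p:codazzi}
Let $\e>0$, let $f$ be a smooth solution of \eqref{EL}, and put
$\tau=\sigma\circ J$.
\begin{itemize}
\item[(i)] We have $d^\nabla df=d^\nabla\tau=0$ and
$Q\,dA=\la\nabla\tau\wedge\nabla df\ra$.
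\item[(ii)] The tensor $T=V^*V-\frac1p\tr(b_\e^p)\,\mathrm{Id}$ is
divergence-free. Equivalently, $JTJ$ is a Codazzi tensor.
\end{itemize}
\end{prop}

For $p=1$ and $\e=0$ one has $JTJ=b$, and (ii) becomes the equation
$d^\nabla b=0$ of \cite{BMS}.

\begin{proof}
Write $f_i,\sigma_i$ for the components of $df,\sigma$. The first two equations
are $\nabla_1f_2=\nabla_2f_1$ and $\nabla_1\sigma_1=-\nabla_2\sigma_2$. They give
\[
Q=\la\nabla_1\sigma_2,\nabla_2f_1\ra-\la\nabla_2\sigma_2,\nabla_1f_1\ra
-\la\nabla_1\sigma_1,\nabla_2f_2\ra+\la\nabla_2\sigma_1,\nabla_1f_2\ra ,
\]
which is (i) since $\tau=(\sigma_2,-\sigma_1)$. For (ii), note that
$(V^*V)_{ij}=\la\sigma_i,f_j\ra$, and that
$\sum_i\nabla_i\la\sigma_i,f_j\ra=\sum_i\la\sigma_i,\nabla_jf_i\ra
=\frac1p\nabla_j\tr(b_\e^p)$.
\end{proof}

\section{Continuity of the differential}\label{s:cont}

We now prove a modulus of continuity for the differential of a smooth solution,
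independent of $\e$.

\subsection{Normalized solutions}

We denote by $B_r(y)$ closed Euclidean discs, and $B_r=B_r(0)$.

\begin{defi}[Normalized solution]
A \emph{normalized solution} is a smooth solution of \eqref{EL}, for some $\e>0$,
from $(B_1,e^{2u}|dz|^2)$ to a Riemannian $n$-manifold, such that
$|u|,|du|\leq1$, $\mu_1\leq1$, and the curvature forms of $TB_1$ and of the
pulled-back tangent bundle have norm at most $1$.
\end{defi}

Suppose that $f$ is normalized and that $\mu_1\leq\Lambda$ on
$B_r(y)\subset B_1$. Divide lengths by $r$ in the domain and by $r\Lambda$ in the
target. Then $z\mapsto f(y+rz)$ is a normalized solution with parameter
$\e/\Lambda$, and integrals of $Q$ are divided by $\Lambda^p$. We call this
\emph{rescaling $B_r(y)$ with factor $\Lambda$}.

Likewise, let $f$ be a smooth solution on $S$ with $\mu_1\leq\Lambda$. The
curvature of $f^*TM$ is $O(\Lambda^2)$. So around any point an isothermal disc of
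radius
\begin{equation}\label{radius}
r=r_0/(1+\Lambda)
\end{equation}
rescales to a normalized solution, for a small $r_0$ depending only on $(S,h)$
and $M$. One $r_0$ serves for all $h$ of constant curvature in $[-1,0]$ and
injectivity radius at least $1/2$.

For a normalized solution we trivialize both bundles orthonormally by parallel
transport along rays from $0$. The connection forms are then bounded.
Oscillations of sections refer to this trivialization, and integrals are
Euclidean.

\begin{notation}
In the local estimates, $C$ denotes constants depending only on $n$, and $P$
denotes constants of the form $Cp^C$. Both may change from line to line. The
symbol $\lesssim$ hides a constant depending only on $p$ and $n$.
\end{notation}

\subsection{The energy inequality}

\begin{lemma}[Energy inequality]\label{l:energy}
Let $f$ be normalized, let $B_r(y)\subset B_1$, and put
$E(r)=\int_{B_r(y)}(Q+1)$. Then
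\begin{gather}
|dV|^2\leq P(Q+1),\qquad \osc_{\partial B_r(y)}V\leq P\,(rE')^{1/2},\label{e1}\\
E\leq P\,(rE')^{1/2}\osc_{\partial B_r(y)}df+Pr^2,\label{e2}\\
\int_{B_{1/2}}Q\leq P\int_{B_1}\mu_1^p .\label{e3}
\end{gather}
\end{lemma}

\begin{proof}
Inequalities \eqref{e1} follow from \eqref{a1} and Cauchy--Schwarz. Let $Z$ be a
constant section, and let $\mathcal R$ denote curvature. By Proposition
\ref{p:codazzi}(i),
\[
Q\,dA=-d\la df-Z,\nabla\tau\ra-\la\nabla Z\wedge\nabla\tau\ra
+\la df-Z,\mathcal R\tau\ra .
\]
By \eqref{a2}, $|\nabla\tau|^2\leq P\mu_1^{p-2}Q$. For \eqref{e2}, let $Z$ be a
value of $df$ on $\partial B_r(y)$ and apply Stokes' theorem. The last two terms
are bounded by $P(\sqrt Q+1)$, and $\sqrt Q$ is absorbed by Young's inequality.
For \eqref{e3}, take $Z=0$, multiply by the square of a cut-off function and
integrate by parts, using $|df||\nabla\tau|\leq P\mu_1^{p/2}\sqrt Q$.
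\end{proof}

\subsection{Filling the hole}

Part (i) of the next lemma is classical \cite{Mo,Wi}. Logarithmic versions in the
spirit of (ii) appear in \cite{FS}.

\begin{lemma}[Hole filling]\label{l:hole}
Let $A\geq1$.
\begin{itemize}
\item[(i)] Let $E\geq0$ satisfy $E\leq A\,rE'+Nr^{2\alpha}$ on $(0,r_1]$, where
$N\geq0$ and $0<4\alpha A\leq1$. Then
$E(r)\leq(r/r_1)^{2\alpha}E(r_1)+2Nr^{2\alpha}$.
\item[(ii)] Let $W$ be a $C^1$ map from $B_1$ to a Euclidean space. Suppose that
for each $y\in B_{1/2}$ there is a positive $C^1$ function $E_y$ on $(0,1/2]$
with
\[
\int_{\partial B_r(y)}|dW|^2\leq AE_y'(r),\qquad
E_y\leq A\,(rE_y')^{\frac12+\frac1p}.
\]
Then for $r\leq1/8$ we have $E_y(r)\leq A'$ and
$\osc_{B_r}W\leq A'|\log r|^{-2/(p-2)}$, where $A'$ depends only on $A$ and $p$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), integrate $(r^{-1/A}E)'\geq-(N/A)\,r^{2\alpha-1-1/A}$.

In (ii) we let implicit constants depend on $A$. Put $g(t)=E_y(e^{-t}/2)$ and
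$k=\frac{p+2}{p-2}$. Then $-g'\geq(g/A)^{1+1/k}$, so that $(g^{-1/k})'\gtrsim1$
and $g(t)\lesssim t^{-k}$. The mean $w(t)$ of $W$ on the circle of centre $y$ and
radius $e^{-t}/2$ satisfies $|w'|\lesssim(-g')^{1/2}$. Hence
\[
\int_t^{2t}|w'|\lesssim(t\,g(t))^{1/2}\lesssim t^{-2/(p-2)} .
\]
Sum this over $t,2t,4t,\dots$. We find that $W(y)$ differs from its mean on
$B_r(y)$ by $\lesssim|\log r|^{-2/(p-2)}$. If $|y|\leq r$, the Poincar\'e
inequality shows that this mean differs from the mean on $B_{2r}$ by
$\lesssim E_0(2r)^{1/2}\lesssim|\log r|^{-k/2}$. Since $k/2>2/(p-2)$, the claim
follows.
\end{proof}

\begin{prop}[Modulus of continuity]\label{p:cont}
For every $\delta>0$ there is $\theta=\theta(p,n,\delta)\in(0,1/8]$ such that
every normalized solution has $\osc_{B_\theta}df\leq\delta$. In particular
$\osc_{B_\theta}\mu_i\leq\delta$.
\end{prop}

\begin{proof}
In Lemma \ref{l:energy}, \eqref{e1} and \eqref{a4} give
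$\osc_{\partial B_r(y)}df\lesssim(rE')^{1/p}$. Also $r^2\leq\min(1,rE')$. So
\eqref{e2} yields $E\lesssim(rE')^{1/2+1/p}$. Apply Lemma \ref{l:hole}(ii) to $V$,
and use \eqref{a4} again.
\end{proof}

\section{H\"older continuity of the differential}\label{s:holder}

The aim of this section is the following estimate, from which Theorem \ref{A}
will be deduced.

\begin{prop}[Decay of the second-order energy]\label{p:decay}
There is $\beta=\beta(p,n)>0$ such that every normalized solution satisfies
\begin{equation}\label{decay}
\int_{B_r}Q\lesssim r^{2\beta}\qquad\text{for }r\leq1/2 .
\end{equation}
\end{prop}

By continuity and scaling, only one case is difficult.

\begin{prop}[Decay near rank one]\label{p:one}
There are $\delta\in(0,1/8]$ and $\beta>0$, depending only on $p$ and $n$, such
that \eqref{decay} holds for every normalized solution with
\begin{equation}\label{one}
\mu_1\geq1/4\quad\text{and}\quad\mu_2\leq\delta\qquad\text{on }B_1 .
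\end{equation}
\end{prop}

Under \eqref{one} the system splits into a uniformly elliptic part and a
degenerate part. We estimate the first on round discs and the second on thin
ellipses, and then show that the coupling between them is small.

\subsection{Splitting the system}

Assume \eqref{one} with $\delta\leq1/8$. The eigenvalues of $b^2$ are distinct, so
there is a smooth positive orthonormal eigenframe $(e_1,e_2)$. Let $\varphi$ be
the angle of $e_1$ with the horizontal, and write $\nabla e_1=\omega\otimes e_2$
and $\omega_i=\omega(e_i)$. Then $\omega-d\varphi$ is bounded. Put
$\lambda=\lambda_1$, $\mu=\mu_2$ and
\[
df(e_1)=\lambda\nu,\quad df(e_2)=\xi,\qquad
\sigma(e_1)=\kappa\nu,\quad\sigma(e_2)=\zeta .
\]
Here $\nu$ is a unit vector, $\xi\perp\nu$, $\mu^2=\e^2+|\xi|^2$,
$\zeta=\mu^{p-2}\xi$ and $\kappa=\lambda\mu_1^{p-2}$. The quantities $\lambda$,
$\kappa$ and $d\kappa/d\lambda$ lie between positive constants depending on $p$.

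Let $D$ be $\nabla$ followed by the projection to $\nu^\perp$. The equations
$d^\nabla df=0$ and $\Div\sigma=0$ have the following components along $\nu$ and
along $\nu^\perp$:
\begin{align}
\nabla_2\lambda-\lambda\omega_1&=-\la\xi,\nabla_1\nu\ra,&
\nabla_1\kappa+\kappa\omega_2&=\la\zeta,\nabla_2\nu\ra,\label{sys1}\\
\lambda\nabla_2\nu&=D_1\xi+\omega_2\xi,&
\kappa\nabla_1\nu&=-D_2\zeta+\omega_1\zeta.\label{sys2}
\end{align}
To these two systems we attach the densities
\[
Q_1=|d\lambda|^2+|d\varphi|^2+1,\qquad
Q_2=|D_1\xi|^2+\mu^{p-2}|D_2\xi|^2+\mu^2Q_1 .
\]
Since $|D_2\zeta|\lesssim\mu^{p-2}|D_2\xi|$ and
$\nabla\xi=D\xi-\la\xi,\nabla\nu\ra\nu$, equations \eqref{sys2} give
\begin{equation}\label{nu}
|\nabla_1\nu|^2\lesssim\mu^{p-2}Q_2,\qquad|\nabla_2\nu|^2\lesssim Q_2,\qquad
|d\xi(e_1)|^2+\mu^{p-2}|d\xi(e_2)|^2\lesssim Q_2 .
\end{equation}

\begin{lemma}[Energy inequalities for the two parts]\label{l:two}
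We have $Q\lesssim Q_1+Q_2$. The function $I(r)=\int_{B_r}Q_1$ satisfies
\begin{equation}\label{I}
I(1/2)\lesssim1,\qquad I\lesssim rI'+\int_{B_r}\mu^pQ_2 .
\end{equation}
If $\mu\leq m$ on a solid ellipse $\Omega\subset B_1$, respectively on
$B_{2r}\subset B_1$, then
\begin{align}
\int_\Omega Q_2&\lesssim\osc_{\partial\Omega}\xi\cdot
\int_{\partial\Omega}|\nabla_{\mathrm{tan}}\nu|+m^2\int_\Omega Q_1,\label{ell}\\
\int_{B_r}Q_2&\lesssim(\osc_{B_{2r}}\xi)^2+m^2I(2r),\label{round}
\end{align}
where $\nabla_{\mathrm{tan}}$ is the derivative along $\partial\Omega$.
\end{lemma}

\begin{proof}
By \eqref{a1}, $Q$ is comparable to $|\nabla V|^2$. Differentiating
$V(e_1)=\lambda\mu_1^{(p-2)/2}\nu$ and $V(e_2)=\mu^{(p-2)/2}\xi$ gives
$Q\lesssim Q_1+Q_2$. The gap between the eigenvalues of $V^*V$ is $\gtrsim1$, so
$|d\lambda|+|\omega|\lesssim|\nabla V|$, and $I(1/2)\lesssim1$ by \eqref{e3}.

By \eqref{nu}, the right-hand sides in \eqref{sys1} are
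$\lesssim(\mu^pQ_2)^{1/2}$. Up to errors $\lesssim1+(\mu^pQ_2)^{1/2}$ we thus have
$\nabla_2\lambda=\lambda\nabla_1\varphi$ and
$\frac{d\kappa}{d\lambda}\nabla_1\lambda=-\kappa\nabla_2\varphi$. By Young's
inequality there are constants $c_1,c_2>0$, depending on $p$ and $n$, with
\[
c_1Q_1\leq(d\varphi\wedge d\lambda)(e_1,e_2)+c_2(1+\mu^pQ_2).
\]
If $\varphi_0$ is a value of $\varphi$ on $\partial B_r$, then
$\int_{B_r}d\varphi\wedge d\lambda=\int_{\partial B_r}(\varphi-\varphi_0)d\lambda
\lesssim rI'$. As $r^2\leq rI'$, this proves \eqref{I}.

Next, \eqref{sys2} gives
\[
\la\nabla\xi\wedge\nabla\nu\ra(e_1,e_2)
=\lambda^{-1}\la D_1\xi,D_1\xi+\omega_2\xi\ra
+\kappa^{-1}\la D_2\xi,D_2\zeta-\omega_1\zeta\ra .
\]
Since $\la D_2\xi,D_2\zeta\ra\geq\mu^{p-2}|D_2\xi|^2$, this is at least
$c_1Q_2-c_2\mu^2Q_1$, after changing the constants. For a constant section $\xi_0$
with $|\xi_0|\leq m$,
\[
\la\nabla\xi\wedge\nabla\nu\ra=d\la\xi-\xi_0,\nabla\nu\ra
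+\la\nabla\xi_0\wedge\nabla\nu\ra-\la\xi-\xi_0,\mathcal R\nu\ra ,
\]
and the last two terms are $\lesssim m\sqrt{Q_2}+m^2$. Now \eqref{ell} follows
from Stokes' theorem, and \eqref{round} from a cut-off function, as in Lemma
\ref{l:energy}.
\end{proof}

\subsection{Thin ellipses}

In this subsection and the next, $\alpha>0$ is small in terms of $p$ and $n$, with
$\alpha(p-2)\leq1$, and $\delta$ is small in terms of $p,n,\alpha$. Implicit
constants are independent of $\alpha$, of $\delta$ and of the number $K$ below.

The shape of the ellipses will depend on the size of the solution, as in
DiBenedetto's method of intrinsic scaling \cite{DiB}.

\begin{lemma}[Control of the degenerate part]\label{l:thin}
Assume \eqref{one}, and suppose that for some $K\geq1$
\begin{equation}\label{HK}
\int_{B_r(y)}Q_1\leq K^2r^{2\alpha}\qquad\text{for all }B_r(y)\subset B_1 .
\end{equation}
Then for $x,z\in B_{1/2}$ with $\mu(z)\leq\mu(x)$,
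\begin{equation}\label{xi}
|\xi(z)-\xi(x)|\lesssim\alpha^{-1}K\,\mu(x)^{(1-p)/2}\,|z-x|^\alpha .
\end{equation}
\end{lemma}

\begin{proof}
For $0<m\leq\delta$ define $a$ and $R$ by
\[
a=m^{(p-2)/2},\qquad KR^\alpha=am .
\]
Then $R\leq1/8$ for small $\delta$. Rotate coordinates so that $\varphi(x)=0$. Put
$\Psi(y_1,y_2)=x+(Ry_1,aRy_2)$ and $\Omega_m=\Psi(B_1)$. By \eqref{HK} and
Morrey's Dirichlet growth theorem \cite{Mo}, on $\Omega_m$ we have
$|\varphi|\leq C\alpha^{-1}am\leq a$. So, for every $1$-form $\eta$,
\begin{equation}\label{pull}
|\Psi^*\eta|\lesssim R\,\big(|\eta(e_1)|+a|\eta(e_2)|\big).
\end{equation}

\emph{Step 1: reducing the oscillation.} Suppose that $\mu\leq m$ on $\Omega_m$.
On $B_1$ define
\[
\hat Q=(R/m)^2Q_2\circ\Psi,\quad\hat\xi=m^{-1}\xi\circ\Psi,\quad
\hat\mu=m^{-1}\mu\circ\Psi,\quad W=\hat\mu^{(p-2)/2}\hat\xi .
\]
By \eqref{nu} and \eqref{pull},
\[
|\Psi^*\nabla\nu|^2\lesssim a^2m^2\hat Q,\qquad
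|dW|^2\lesssim\hat\mu^{p-2}|d\hat\xi|^2\lesssim\hat Q .
\]
For $B_r(y)\subset B_1$ let $H(r)=\int_{B_r(y)}\hat Q$. Apply \eqref{ell} to
$\Psi(B_r(y))$. The left-hand side is $am^2H(r)$. This ellipse lies in a disc of
radius $rR$, so the integral of $Q_1$ over it is at most $a^2m^2r^{2\alpha}$.
Dividing by $am^2$ we obtain
\begin{equation}\label{H}
H\lesssim(rH')^{1/2}\osc_{\partial B_r(y)}\hat\xi+m\,r^{2\alpha}.
\end{equation}
By \eqref{a4}, applied with parameter $\e/m$ to matrices with one non-zero column,
the oscillation is $\lesssim(rH')^{1/p}$.

Put $E_y=H+mr^{2\alpha}$. Since $rE_y'\geq\alpha mr^{2\alpha}$, we have
\[
mr^{2\alpha}\leq m^{\frac12-\frac1p}\alpha^{-1}(rE_y')^{\frac12+\frac1p}
\leq(rE_y')^{\frac12+\frac1p}
\]
for small $\delta$. So Lemma \ref{l:hole}(ii) applies to $W$, with $A$ depending
only on $p$ and $n$. Together with \eqref{a4}, it gives $\theta=\theta(p,n)$ such
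that
\begin{equation}\label{step1}
\osc_{B_\theta}\hat\mu\leq\osc_{B_\theta}\hat\xi\leq\tfrac18,\qquad
\int_{B_\theta}\hat Q\lesssim1 .
\end{equation}

\emph{Step 2: iteration.} We take $\alpha$ so small that
$2^{-p/(2\alpha)}\leq\theta$. Then $\Omega_{m/2}\subset\Psi(B_\theta)$. If
$\mu(x)\leq m/4$, then \eqref{step1} gives $\mu\leq m/2$ on $\Omega_{m/2}$, and
Step 1 applies to $m/2$. Start from $m=\delta$. As $\mu(x)\geq\e>0$, the process
stops at some $m$ with $\mu(x)\leq m<4\mu(x)$. For this $m$ we have
$\hat\mu\geq1/8$ on $B_\theta$.

\emph{Step 3: the last ellipse.} Now $|d\hat\xi|^2\lesssim\hat Q$ on $B_\theta$.
So \eqref{H} gives $H\lesssim rH'+r^{2\alpha}$ for $y\in B_{\theta/2}$ and
$r\leq\theta/2$. By Lemma \ref{l:hole}(i) and \eqref{step1},
$H\lesssim r^{2\alpha}$. Morrey's theorem then gives
$|\hat\xi(y)-\hat\xi(0)|\lesssim\alpha^{-1}|y|^\alpha$ on $B_{\theta/8}$. Therefore
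\[
|\xi(z)-\xi(x)|\lesssim\alpha^{-1}m\Big(\frac{|z-x|}{aR}\Big)^\alpha
\]
if $|z-x|\leq\theta aR/8$. For the remaining $z$ in the statement the same bound
holds, because the left-hand side is at most $2m$. Finally,
$m(aR)^{-\alpha}=Ka^{-1-\alpha}\leq Km^{(1-p)/2}$.
\end{proof}

\subsection{Decay of the energy}

We can now combine the two parts.

\begin{proof}[Proof of Proposition \ref{p:one}]
Suppose first that \eqref{HK} holds. Let $r\leq1/4$ and $m=\max_{B_{2r}}\mu$. Apply
\eqref{xi} at a point $x$ where this maximum is attained. With \eqref{round}, we
get
\[
\int_{B_r}\mu^pQ_2\lesssim m^p\big(\alpha^{-2}m^{1-p}+m^2\big)K^2r^{2\alpha}
\lesssim\alpha^{-2}\delta K^2r^{2\alpha}.
\]
So \eqref{I} and Lemma \ref{l:hole}(i) give
\begin{equation}\label{improve}
I(r)\lesssim(1+\alpha^{-2}\delta K^2)\,r^{2\alpha}\qquad\text{for }r\leq1/4 .
\end{equation}

In general, put $d_y=1-|y|$ and
\[
N=\sup\Big\{(d_y/r)^{2\alpha}\int_{B_r(y)}Q_1\ :\ 0<r\leq d_y/2\Big\}.
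\]
This is finite, since $f$ is smooth on the closed disc. Rescaling with factor $1$
preserves \eqref{one} and the integrals of $Q_1-1$. The rescaling of
$B_{d_y/4}(y)$ satisfies \eqref{HK} with $K^2=N+\pi$. So \eqref{improve} bounds
the terms of the supremum with $r\leq d_y/16$. The other terms are $\lesssim1$, by
the first inequality of \eqref{I} for the rescaling of $B_{d_y}(y)$. Thus
$N\lesssim1+\alpha^{-2}\delta(N+\pi)$, and $N\lesssim1$ for small $\delta$.

Now fix $\alpha$ and $\delta$. After rescaling $B_{1/4}$, condition \eqref{HK}
holds with $K\lesssim1$. With $m$ as above,
\[
\osc_{B_{2r}}\xi\lesssim\min\big(m,\,m^{(1-p)/2}r^\alpha\big)
\leq r^{2\alpha/(p+1)} .
\]
By \eqref{round} and $Q\lesssim Q_1+Q_2$, estimate \eqref{decay} holds for small
$r$ with $\beta=2\alpha/(p+1)$. For the other $r$ it follows from \eqref{e3}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:decay}]
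Take $\delta$ from Proposition \ref{p:one}. By Proposition \ref{p:cont} there is
$\theta$ with $\osc_{B_\theta}\mu_i\leq\delta/2$ for all normalized solutions.

Suppose that $\mu_1>1/2$ somewhere in $B_\theta$. After rescaling $B_\theta$ with
factor $1$, either \eqref{one} holds or $\mu_2\geq\delta/2$ everywhere. In the
first case Proposition \ref{p:one} applies. In the second, \eqref{a3}, \eqref{e1}
and \eqref{e2} give $E\lesssim rE'$, and Lemma \ref{l:hole}(i) applies. In view of
\eqref{e3}, both cases yield \eqref{decay} for some $\beta$. Decrease $\beta$ so
that $\theta^{2\beta}\geq2^{-p}$.

Otherwise, rescale $B_\theta$ with factor $1/2$ and repeat. Since $\e>0$, we reach
the previous situation after a finite number $j_0$ of steps. Given $r\leq1/2$, let
$j\leq j_0$ be maximal with $r\leq\theta^j/2$. Then
\[
\int_{B_r}Q\lesssim2^{-jp}(r/\theta^j)^{2\beta}\leq r^{2\beta}.
\]
Indeed, the first inequality is the case just treated if $j=j_0$. If $j<j_0$, it
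follows from \eqref{e3}, because $r/\theta^j>\theta/2$.
\end{proof}

\subsection{Removing the regularization}

\begin{cor}[Global estimate]\label{c:global}
Let $\e>0$ and let $f:S\to M$ be a smooth solution of \eqref{EL}. Its
$C^{1,2\beta/p}$ norm is bounded in terms of $p$, $M$, the number $r_0$ of
\eqref{radius}, and the largest integral of $\tr(b_\e^p)$ over a metric ball of
radius $1$ in $S$.
\end{cor}

\begin{proof}
Let $\Lambda=\max\mu_1$, and rescale the disc \eqref{radius} around a maximum
point. By Proposition \ref{p:cont}, the rescaled solution has $\mu_1\geq1/2$ on a
disc of definite size. So the energy of the original disc is
$\gtrsim r_0^2\Lambda^p(1+\Lambda)^{-2}$. As $p>2$, this bounds $\Lambda$. Now
apply Proposition \ref{p:decay} around every point. By \eqref{e1} and Morrey's
theorem, $V$ is bounded in $C^\beta$. By \eqref{a4}, $df$ is bounded in
$C^{2\beta/p}$.
\end{proof}

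\begin{proof}[Proof of Theorem \ref{A}]
With $s=\e^{-2}$, equation \eqref{EL} reads
\begin{equation}\label{path}
\Div\big(df\circ(1+sb^2)^{(p-2)/2}\big)=0 .
\end{equation}
Consider the set of $s\in[0,\infty)$ for which it has a smooth solution in the
given class. It contains $0$, by the existence of harmonic maps \cite{ES}.

The linearized operator is self-adjoint and strongly elliptic. It is positive by
Proposition \ref{p:convex}, whose proof also covers $s=0$. So the set is open, by
the implicit function theorem. Solutions are minimizers, and hence have bounded
energy when $s$ ranges in a compact subset of $(0,\infty)$. Corollary
\ref{c:global} and the Schauder estimates then show that the set is closed.

We obtain a unique smooth solution $f_{p,\e}$ for every $\e>0$. These form a
$C^1$-continuous path, which starts at $s=0$ from the harmonic map. For
$\e\leq1$ they are bounded in $C^{1,2\beta/p}$. A $C^1$ limit $f$ along a sequence
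$\e\to0$ satisfies $F_p(f)\leq\lim F_{p,\e}(g)=F_p(g)$ for every competitor $g$. So
$f$ is the unique minimizer $f_p$, and
\begin{equation}\label{conv}
f_{p,\e}\to f_p\quad\text{in }C^1\text{ as }\e\to0 .
\end{equation}
In particular $f_p$ satisfies the estimate of Corollary \ref{c:global}. On compact
sets where $df_p$ has rank two, the equations \eqref{EL} are elliptic uniformly in
$\e$, and the Schauder estimates give smoothness.
\end{proof}

\section{The Lipschitz constant}\label{s:lip}

The constants of Proposition \ref{p:cont} grow too fast with $p$ to give Theorem
\ref{B}. In this section we use the Codazzi tensor $JTJ$ to get a bound with
polynomial constants.

\begin{prop}[Polynomial lower bound for the energy]\label{p:poly}
A normalized solution with $\mu_1(0)=1$ and $\e\leq1/2$ satisfies
$\int_{B_1}\mu_1^p\geq1/P$.
\end{prop}

\subsection{A Beltrami inequality}

Let $x_i=\lambda_i^2\mu_i^{p-2}$ be the eigenvalues of $V^*V$. They are Lipschitz
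functions. In the frame $(e^{-u}\partial_x,e^{-u}\partial_y)$ put
$\Phi=T_{11}-T_{22}-2iT_{12}$, so that $|\Phi|=x_1-x_2$. The next lemma is a
vectorial form of the quasiregularity of the gradient of a $p$-harmonic function
\cite{BI}.

\begin{lemma}[Beltrami inequality]\label{l:belt}
For a normalized solution,
$|\dbar\Phi|\leq(1-\frac1p)|\partial\Phi|+C(|dx_2|+1)$ almost everywhere.
\end{lemma}

\begin{proof}
By Proposition \ref{p:codazzi}(ii), $|\dbar\Phi+\partial\tr T|\leq C$. We have
$\tr T=g(x_1)+g(x_2)$, where $g$ is defined by $g(x_i)=x_i-\frac2p\mu_i^p$, and
\[
g'(x_i)=1-\frac{2\mu_i^2}{2\mu_i^2+(p-2)\lambda_i^2}\in\Big[0,1-\frac2p\Big].
\]
Since $x_1=|\Phi|+x_2$, it follows that
$|\partial\tr T|\leq(\frac12-\frac1p)(|\partial\Phi|+|\dbar\Phi|)+2|\partial x_2|$.
Rearranging gives the claim with the factor $\frac{p-2}{p+2}\leq1-\frac1p$.
\end{proof}

Given $\rho>0$, let $r_j=2^{-j}\rho$ and $A_j=B_{r_j}\setminus B_{r_{j+1}}$ for
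$j\in\Z$. Let $\vartheta=c/p$, for a small absolute constant $c$, and define $s$ by
$2/s=1+\vartheta/3$. Put $\|H\|_j=r_j^{1-2/s}\|H\|_{L^s(A_j)}$. For Lipschitz $w$
with compact support, the Cauchy--Pompeiu formula and H\"older's inequality give
\begin{equation}\label{cauchy}
|w(0)|\leq C\sum_j\|\dbar w\|_j .
\end{equation}

\begin{lemma}[Pointwise bound]\label{l:point}
If $w$ is smooth with compact support and
$|\dbar w|\leq(1-\frac1p)|\partial w|+H$, then $|w(0)|\leq Cp^2\sum_j\|H\|_j$.
\end{lemma}

\begin{proof}
The Beurling transform sends $\dbar w$ to $\partial w$ and is an isometry of
$L^2$. Let $m_j=\min(|z|/r_j,r_j/|z|)$. The weight $m_j^{3/4}$ is in the
Muckenhoupt class $A_{3/2}$, with a constant independent of $r_j$. So the
transform has norm at most $C$ for $\|m_j^{1/2}\cdot\|_{L^{3/2}}$
\cite[Chapter V]{St}. By interpolation with change of measure \cite{SW}, it has
norm at most $C^\vartheta$ for $\|m_j^{\vartheta/2}\cdot\|_{L^s}$.

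Choose $c$ such that $C^\vartheta(1-\frac1p)\leq1-\frac1{2p}$. Then
$\|m_j^{\vartheta/2}\dbar w\|_{L^s}\leq2p\|m_j^{\vartheta/2}H\|_{L^s}$, and so
\[
\|\dbar w\|_j\leq Cp\sum_i2^{-|i-j|\vartheta/6}\|H\|_i .
\]
Sum over $j$ and use \eqref{cauchy}.
\end{proof}

\subsection{The small singular value}

It remains to control $dx_2$. Where $x_2$ is small it contributes little, and
where it is not small the energy decays quickly.

\begin{lemma}[Summability over scales]\label{l:sum}
Let $f$ be normalized, $\rho\leq1/2$ and $E(r)=\int_{B_r}(Q+1)$. Then
\[
\sum_{j\geq0}\|dx_2\|_j\leq P\big(E(\rho)+E(\rho)^{1/2}\big).
\]
\end{lemma}

\begin{proof}
Let $v=\sqrt{x_2}\leq1$. It is a singular value of $V$, so $|dv|\leq|dV|$. Put
$o_j=(E(r_j)-E(r_{j+1}))^{1/2}$. Choose $r\in(r_{j+1},r_j)$ with
$rE'(r)\leq2o_j^2$, and let $v_j$ be the minimum of $v$ on $\partial B_r$.

By \eqref{e1}, $\|dv\|_{L^2(A_j)}\leq Po_j$ and the mean of $v$ on $A_j$ is at most
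$v_j+Po_j$. The Sobolev--Poincar\'e constant of $W^{1,2}\subset L^t$ on a fixed
annulus is at most $Ct$. We use it with $t=6/\vartheta$, for which
$1/s=1/2+1/t$. H\"older's inequality applied to $dx_2=2v\,dv$ gives
\[
\|dx_2\|_j\leq P(v_j+o_j)\,o_j .
\]

On $\partial B_r$ we have $\mu_2^{(p-2)/2}\geq v\geq v_j$. So \eqref{a3} and
\eqref{e1} give $v_j\osc_{\partial B_r}df\leq Po_j$. Since $r^2\leq o_j^2$ and
$E(r_j)\leq E(r)+o_j^2$, inequality \eqref{e2} yields $v_jE(r_j)\leq Po_j^2$. Hence
\[
v_jo_j\leq v_j^{1/2}o_j\leq\frac{Po_j^2}{E(r_j)^{1/2}}
\leq2P\big(E(r_j)^{1/2}-E(r_{j+1})^{1/2}\big).
\]
Both this sum and $\sum o_j^2$ telescope.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:poly}]
Let $\rho\leq1/2$ and suppose that $\int_{B_1}\mu_1^p\leq\rho^4$. Then
$E(\rho)\leq P\rho^2$ by \eqref{e3}. Let $\chi$ be a cut-off function supported in
$B_\rho$ and equal to $1$ on $B_{\rho/2}$. Since $x_1^2\leq\mu_1^p$, we have
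$\|x_1d\chi\|_0\leq C\rho^{-1}\|x_1\|_{L^2}\leq C\rho$.

Apply Lemma \ref{l:point} to $\chi\Phi$, with
$H=C\chi(|dx_2|+1)+Cx_1|d\chi|$, and apply \eqref{cauchy} to $\chi x_2$. By Lemma
\ref{l:sum},
\[
3/4\leq1-\e^2=x_1(0)=|\Phi(0)|+x_2(0)\leq P\rho .
\]
For this last $P$, which we may take larger than $1$, the choice $\rho=1/(2P)$ is
therefore impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Note that $L>0$. Let $\e\leq L/2$, and let $\Lambda\geq L$ be the maximum of $\mu_1$
for $f_{p,\e}$. Rescale the disc \eqref{radius} around a maximum point.
Proposition \ref{p:poly} gives
\[
r_0^2\Lambda^p\leq P(1+\Lambda)^2F_{p,\e}(f_{p,\e}).
\]
Let $\e\to0$, using \eqref{conv}. We have $1+\Lambda\leq(1+1/L)\Lambda$ and
$F_p(f_p)\leq2\,\mathrm{Area}(S)L^p$. So $(\Lip(f_p)/L)^{p-2}\leq C'p^{C}$, with
$C'$ independent of $p$. Taking the root of order $p-2$ proves the theorem.
\end{proof}

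\section{Maps between hyperbolic surfaces}\label{s:surf}

In this section $M=(S,h^\star)$ is hyperbolic, and maps are homotopic to the
identity. We prove the two parts of Theorem \ref{C}.

\subsection{Approximation by diffeomorphisms}

We use the nodal set argument of the Rad\'o--Kneser--Choquet theorem. See
\cite{AS} for its use with $p$-Laplace equations in the plane.

\begin{proof}[Proof of Theorem \ref{C}(i)]
By \eqref{conv}, it is enough to show that all solutions of \eqref{path} are
diffeomorphisms. This holds for $s=0$ by \cite{Sa,SY}, and it is an open condition
on $s$. We show that it is closed.

Let $f$ be a solution which is a limit of diffeomorphisms, and lift it to
$\tilde f:\widetilde S\to\HH^2\subset\R^{2,1}$. The lift is proper and is a uniform
limit of homeomorphisms. So the preimage of a compact segment is connected, being
a decreasing intersection of compact connected sets. Hence the preimage of an open
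half-plane is connected.

Suppose that $d\tilde f$ is singular at $x$. Choose a non-zero $v\in\R^{2,1}$
orthogonal to $\tilde f(x)$ and to the image of $d\tilde f_x$, and put
$w=\la\tilde f,v\ra$. Then $w\not\equiv0$, and $w$ and $dw$ vanish at $x$. With the
smooth positive tensor $G=(1+sb^2)^{(p-2)/2}$, equation \eqref{path} gives
\[
\Div(G\nabla w)=\tr(Gb^2)\,w .
\]
By \cite{HW}, in suitable coordinates the leading term of $w$ at $x$ is a non-zero
harmonic polynomial of degree at least two. So there are four short segments
issuing from $x$ on which the sign of $w$ alternates.

The open set $\{w>0\}$ is connected. The two positive segments therefore extend to
a Jordan curve in $\{w>0\}\cup\{x\}$, and this curve encloses one of the negative
segments. This contradicts the maximum principle. So $f$ is a local diffeomorphism
of degree one, and hence a diffeomorphism.
\end{proof}

\subsection{Collapse of an annulus}

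Near a closed geodesic $\gamma^\star$ of length $\ell^\star$ we use Fermi
coordinates, in which $h^\star=d\rho^2+\cosh^2\!\rho\,dt^2$ and
$t\in\R/\ell^\star\Z$. For $f=(\rho,t)$ and $G=b^{p-2}$, equation \eqref{EL} with
$\e=0$ becomes, in the weak sense,
\begin{equation}\label{fermi}
\Div(\cosh^2\!\rho\;G\nabla t)=0,\qquad
\Div(G\nabla\rho)=\sinh\rho\cosh\rho\,\la G\nabla t,\nabla t\ra .
\end{equation}
We first make $f_p$ close in $C^1$ to a projection onto $\gamma^\star$. We then show
that $\rho$ vanishes, by the energy method for dead cores \cite{ADS}.

\begin{proof}[Proof of Theorem \ref{C}(ii)]
Let $(S,h^\star)$ be the double of a hyperbolic surface $\Sigma$ with geodesic
boundary. Let $\iota$ be the reflection, and $\gamma^\star$ a component of
$\partial\Sigma$. Change the length of this component to $\ell$, keep the other
Fenchel--Nielsen coordinates of $\Sigma$, and double. This gives a metric $h_\ell$
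with a closed geodesic $\gamma$ of length $\ell$. Let
$f:(S,h_\ell)\to(S,h^\star)$ be the minimizer. By uniqueness it commutes with
$\iota$. We let $\ell\to0$.

\emph{Step 1: convergence to a projection.} On the collar
$\{\ell\cosh s\leq1\}$ of $\gamma$ the metric is $ds^2+\ell^2\cosh^2\!s\,d\theta^2$,
with $\theta\in\R/\Z$. The image of each circle $s=\mathrm{const}$ has length at
least $\ell^\star$. By Jensen's inequality, the integral of $\tr(b^p)$ over this
circle is at least $(\ell^\star)^p(\ell\cosh s)^{1-p}$.

The projection $(s,\theta)\mapsto(0,\ell^\star\theta)$ attains all these bounds.
The complement of the collar converges smoothly as $\ell\to0$, so the projection
extends to a competitor with bounded Lipschitz constant on the complement. Hence
$F_p(f)$ exceeds the integral of the lower bounds by $O(1)$.

Now use the metric $\ell^{-2}h_\ell$ on the domain. This multiplies energies by
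$\ell^{p-2}$, so the excess tends to $0$. In particular the energy of every unit
ball is bounded. The injectivity radius is $1/2$, so Corollary \ref{c:global}
bounds $f$ in $C^{1,2\beta/p}$ independently of $\ell$.

Rescale $s$ accordingly. On the annulus $|s|\leq1$ the metric tends to
$ds^2+d\theta^2$, and along a subsequence $f$ converges in $C^1$. The limit has no
excess. So it maps each circle to $\gamma^\star$ at constant speed, and its
differential vanishes on $\partial_s$. It is therefore the projection, up to a
rotation of $\gamma^\star$.

\emph{Step 2: adapted coordinates.} The field $Y=\cosh^2\!\rho\;G\nabla t$ is
continuous, divergence-free and $\iota$-invariant. In particular it is tangent to
$\gamma$. So $JY=\nabla w$ for a single-valued $C^1$ function $w$ vanishing on
$\gamma$. As $\ell\to0$, $w$ converges in $C^1$ to a non-zero multiple of $s$. Hence
$(t,w)$ are $C^1$ coordinates on an annulus $\{|w|\leq y_0\}$, with $y_0>0$
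independent of $\ell$.

Let $j=\cosh^2\!\rho\,\la G\nabla t,\nabla t\ra$. Then $|dt\wedge dw|=j\,dA$ and
\[
\la G\nabla t,\nabla w\ra=0,\qquad
\la G\nabla w,\nabla w\ra=j\cosh^2\!\rho\,\det G .
\]
Moreover $\det G=(\lambda_1\lambda_2)^{p-2}$ and
$\lambda_1\lambda_2=j\cosh\rho\,|\rho_w|$. So the second equation of \eqref{fermi}
becomes
\[
\partial_t\big(\rho_t/\cosh^2\!\rho\big)
+\partial_w\big(j^{p-2}\cosh^p\!\rho\;|\rho_w|^{p-2}\rho_w\big)=\tanh\rho ,
\]
where $j$ lies between two positive constants.

\emph{Step 3: extinction.} In this step implicit constants are independent of
$\ell$. Put $I(y)=\int_{|w|<y}(\rho_t^2+|\rho_w|^p+\rho^2)\,dt\,dw$. Test the
equation with $\rho$ and use the Sobolev inequality on the two circles $|w|=y$.
This gives
\[
I(y)\lesssim\int_{|w|=y}|\rho||\rho_w|^{p-1}dt
\lesssim I'(y)^{\frac12}\,I'(y)^{1-\frac1p}=I'(y)^k,\qquad k=\frac32-\frac1p .
\]
Since $p>2$, we have $k>1$. So $(I^{1-1/k})'\gtrsim1$ wherever $I>0$. If
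$I(y_0/2)>0$, it follows that $I(y_0)\gtrsim1$. But $I(y_0)\to0$ by Step 1. For
small $\ell$ in the subsequence, $\rho$ therefore vanishes on $\{|w|<y_0/2\}$.
\end{proof}

\begin{remark}[The exponent must depend on $p$]\label{rk:sharp}
On a flat cylinder with coordinates $(s,\theta)$, the map $(\rho(s),\theta)$ solves
\eqref{fermi} if $(|\rho'|^{p-2}\rho')'=\cosh^{p-1}\!\rho\,\sinh\rho$. Take
$\rho=0$ for $s\leq0$. For small $s>0$ take the positive solution of
$(p-1)(\rho')^p=\cosh^p\!\rho-1$ with $\rho(0)=0$, which exists because $p>2$. Then
$\rho$ is asymptotic to a positive multiple of $s^{p/(p-2)}$. For $p>4$ this local
solution is not $C^{1,\alpha}$ for any $\alpha>2/(p-2)$.
\end{remark}

\section{Questions}\label{s:q}

\subsection{Other dimensions and exponents}

Our estimates rely on the domain being a surface, and we have not treated
$1<p<2$.

\begin{question}
Are Schatten $p$-harmonic maps Lipschitz when the domain has dimension at least
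three? For $1<p<2$, is the minimizer homotopic to the identity between hyperbolic
surfaces a diffeomorphism?
\end{question}

\subsection{The limit $p\to\infty$}

Theorem \ref{B} gives compactness only in the uniform topology, and by Remark
\ref{rk:sharp} no local H\"older estimate for $df_p$ is uniform in $p$.

\begin{question}
Does the whole family $f_p$ converge? Is the local Lipschitz constant of a limit a
continuous function?
\end{question}

\appendix

\section{On the $p$-Schatten energy of linear maps}\label{app}

Let $p>2$ and $\e\geq0$. For $Z\in\Hom(\R^2,\R^n)$ define $\mu_i$, $\sigma(Z)$ and
$V(Z)$ as in Section \ref{s:reg}, with $Z$ in place of $df$. Then
$q(H)=\la d\sigma_Z(H),H\ra$. Norms are Hilbert--Schmidt norms.

\begin{lemma}[Structure inequalities]\label{l:alg}
For all $Z,Z',H\in\Hom(\R^2,\R^n)$,
\begin{gather}
p^{-2}|dV_Z(H)|^2\leq q(H)\leq4p\,|dV_Z(H)|^2,\label{a1}\\
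|d\sigma_Z(H)|^2\leq p\,\mu_1^{p-2}q(H),\label{a2}\\
\mu_2^{(p-2)/2}|H|\leq2\,|dV_Z(H)|,\label{a3}\\
|Z-Z'|\leq C\,|V(Z)-V(Z')|^{2/p},\label{a4}
\end{gather}
where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
Let $\hat Z=\big(\begin{smallmatrix}0&Z^*\\Z&0\end{smallmatrix}\big)$, acting on
$\R^2\oplus\R^n$. Its eigenvalues $a_i$ are $\pm\lambda_1$, $\pm\lambda_2$ and $n-2$
zeros, the latter with eigenvectors in $\R^n$. Put
$\psi_s(t)=t(\e^2+t^2)^{s/2}$. Then $\hat\sigma=\psi_{p-2}(\hat Z)$ and
$\hat V=\psi_{(p-2)/2}(\hat Z)$.

In an eigenbasis of $\hat Z$, the differential of $\psi_s$ multiplies the entry
$\hat H_{ij}$ by the divided difference $\psi_s[a_i,a_j]$
\cite[Theorem V.3.3]{Bh}. Let $m_{ij}=(\e^2+\max(a_i^2,a_j^2))^{1/2}$. Then
\[
\tfrac12m_{ij}^s\leq\psi_s[a_i,a_j]\leq(1+s)\,m_{ij}^s .
\]
The upper bound is the bound for $\psi_s'$. For the lower bound we may assume
$a_i\geq|a_j|$. If $a_j\geq0$, use $\psi_s(a_j)\leq a_jm_{ij}^s$. If $a_j<0$, use
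$\psi_s(a_j)<0$ and $a_i-a_j\leq2a_i$. Whenever $\hat H_{ij}\ne0$ we have
$\mu_2\leq m_{ij}\leq\mu_1$. So \eqref{a1}, \eqref{a2} and \eqref{a3} follow entry
by entry.

For \eqref{a4}, let $\psi=\psi_{(p-2)/2}$. From $\psi'(t)\geq|t|^{(p-2)/2}$ we get
$|a-a'|\leq3|\psi(a)-\psi(a')|^{2/p}$ for all real $a,a'$. Let $c_{ij}$ be the
squared scalar products between orthonormal eigenvectors of $\hat Z$ and of
$\hat Z'$. They sum to $n+2$, and for every function $g$ we have
\[
|g(\hat Z)-g(\hat Z')|^2=\sum_{i,j}c_{ij}\,|g(a_i)-g(a_j')|^2 .
\]
Apply this to the identity and to $\psi$, and conclude by H\"older's inequality.
\end{proof}

\end{document}
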